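\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{tikz}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\strip}{strip}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\p}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\pit}[1]{\medskip\noindent\textit{#1.}}
\tikzset{hd/.style={circle,draw,fill=gray!25,inner sep=1pt,minimum size=11pt}}

\title{Non-realizability of the Torelli group\\ and of normal subgroups with small support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
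A group of mapping classes of a surface is realized by homeomorphisms if it lifts to the homeomorphism group. We prove that the Torelli group of a closed, orientable surface of genus at least eight is not realized by homeomorphisms. The same holds for every term of the Johnson filtration, and for every normal subgroup of the mapping class group that has a nontrivial element of sufficiently small support.
\end{abstract}

\section{Introduction}

Let $S=S_g$ be the closed, oriented surface of genus $g$, and let $\MCG(S)$ be its mapping class group. A \textit{realization} of a subgroup $N\leq\MCG(S)$ is a homomorphism $\sigma:N\to\Homeo^+(S)$ such that $\sigma(f)$ represents $f$ for each $f\in N$. The \textit{Torelli group} $\mathcal I_g$ is the kernel of the action of $\MCG(S)$ on $H_1(S;\mathbb Z)$. We prove the following.

\begin{theorem}\label{maintheorem}
Let $N$ be a normal subgroup of $\MCG(S_g)$. Suppose that either
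\begin{enumerate}[label=(\arabic*)]
\item $g\geq 8$ and the image of $\mathcal I_g$ in $\MCG(S_g)/N$ has no nonabelian free subgroup, or
\item $g\geq 7k+1$ and $N$ contains a nontrivial element supported on a subsurface of genus $k\geq 1$ with one boundary component.
\end{enumerate}
Then $N$ has no realization. In particular, when $g\geq 8$, there is no realization of $\mathcal I_g$, of any term of the Johnson filtration, or of any term of the derived series of $\mathcal I_g$.
\end{theorem}

Mann--Tshishiku posed the problem of showing that $\mathcal I_g$ is not realized by diffeomorphisms \cite[Section 2.2]{MT}. Theorem~\ref{maintheorem} solves this problem for $g\geq 8$, with no regularity assumption. The closest earlier result is due to Chen--Markovic, who showed that $\mathcal I_g$ has no realization by \textit{area-preserving} homeomorphisms when $g\geq 6$ \cite{CM}. Their proof uses the Poincar\'e--Birkhoff theorem and a relation between Dehn twists and bounding pair maps. We assume no invariant measure, and our groups need not contain a power of any Dehn twist. The group $\mathcal I_2$ is free \cite{Mess}, and hence has a realization. We do not settle the cases $3\leq g\leq 7$.

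\p{The realization problem} Kerckhoff realized all finite subgroups of $\MCG(S)$ \cite{Kerckhoff}. Morita proved that in large genus $\MCG(S)$ and its finite index subgroups are not realized by $C^2$ diffeomorphisms \cite{Morita}, and Franks--Handel treated the whole group in class $C^1$ \cite{FH}. Answering a question of Thurston, Markovic \cite{Markovic} and Markovic--\v{S}ari\'c \cite{MS} showed that $\MCG(S)$ is not realized by homeomorphisms when $g\geq 2$; see also Le~Calvez \cite{LeCalvez} and Chen \cite{Chen}. These proofs for homeomorphisms rely on torsion. Farb asked for a description of all subgroups that have a realization \cite[Problem 6.5]{Farb}.

\p{Normal subgroups and small support} Brendle--Margalit proved that a normal subgroup with an element of small support has only the obvious automorphisms \cite{BM}. Hypothesis (2) is modeled on theirs. Some such hypothesis is needed, since $\MCG(S)$ has nontrivial free normal subgroups \cite{DGO} and free groups always have realizations. Normal subgroups of finite index satisfy our hypotheses when $g\geq 8$, but our concern is with subgroups of infinite index.

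\p{The fine 1-curve graph} Booth--Minahan--Shapiro identified $\Homeo(S)$ with the automorphism group of the fine 1-curve graph \cite{BMS}. Theorem~\ref{maintheorem} thus says that the action of $N$ on isotopy classes of curves does not lift to that graph. Our strategy partly resembles theirs, although our proof does not invoke their results. They start from separating curves, which they recognize by the independence of the two sides: the link of such a curve is a join. They then use these curves to tell disjoint pairs from pairs that touch, by finding room for further curves in between. For us, independence means that mapping classes supported on opposite sides commute. This singles out two canonical open sets for each separating curve, and we show that the sets belonging to disjoint curves leave room for a smooth arc between them.

\p{Sketch of the proof of Theorem~\ref{maintheorem}} Suppose that $N$ has a realization, and lift it to the universal cover. We first replace each half-plane bounded by a lift of a separating curve with an equivariant open set. This step adapts Handel's global shadowing \cite{Handel}. The use of shadowing and commutation to find invariant sets goes back to Markovic \cite{Markovic}, and was combined with prime ends by Chen--Markovic \cite{CM}.

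The boundary of such an open set may be very wild. We probe it with paths, called tracks, that follow other separating curves. The order in which two tracks first reach the boundary turns out to depend only on where they start. We use this to force two transverse smooth tracks to meet infinitely often, which is absurd.

\p{Paper outline} Section~\ref{sec:sides} constructs the open sets. Section~\ref{sec:tethers} proves two combinatorial facts about one side of a separating curve. We determine the order of first exits in Section~\ref{sec:exits}, and apply this to crossing tracks in Section~\ref{sec:crossing}. Section~\ref{sec:main} contains the proof of Theorem~\ref{maintheorem}.

\section{Separating curves and their sides}\label{sec:sides}

The aim of this section is Proposition~\ref{sides}, which attaches open sets to the sides of a separating curve. We refer to \cite{FM,CB} for background on mapping classes and laminations.

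\p{Standing assumptions} Fix $k\geq 1$ and $g\geq 7k+1$. A separating curve is \textit{admissible} if both of its sides have genus greater than $k$. Two admissible curves are \textit{compatible} if they are isotopic, or if they are disjoint and cobound a subsurface of genus at least $k$. A normal subgroup $N$ of $\MCG(S)$ is \textit{$k$-ample} if, for each component $Y$ of the complement of one admissible curve or of two distinct compatible curves, $N$ has an element that is supported on $Y$ and pseudo-Anosov on $Y$.

Until Section~\ref{sec:main}, we assume that $N$ is $k$-ample and has a realization $\sigma$.

\p{Half-planes} Give $S$ a hyperbolic metric and represent curves by geodesics. Let $\DD=\HH\cup\partial\HH$ be the compactified universal cover, viewed as the closed unit disk. A \textit{crosscut} is a smooth, properly embedded arc in $\DD$. For a closed half-plane $P\subset\HH$, let $P^*$ be the opposite half-plane, let $I(P)\subset\partial\HH$ be the open interval at infinity of $P$, and set $\depth_P(z)=d(z,P^*)$.

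Let $\widetilde N$ be the group of all lifts of elements of $\sigma(N)$. Each $\gamma\in\widetilde N$ is a quasi-isometry of $\HH$ and extends to a homeomorphism of $\DD$. On $\partial\HH$ it agrees with a lift of any other representative of its mapping class. We write $\gamma\cdot P$ for the half-plane whose interval at infinity is $\gamma(I(P))$, and similarly for geodesics. By the Morse lemma, the Hausdorff distance between $\gamma(P)$ and $\gamma\cdot P$ is bounded in terms of $\gamma$ alone.

A half-plane is \textit{admissible} if it is bounded by a lift of an admissible curve. Two such half-planes are \textit{compatible} if their curves are.

\begin{proposition}\label{sides}
To each admissible half-plane $P$ one can assign a connected open set $U(P)\subset\DD$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item For all $\gamma\in\widetilde N$, we have $\gamma(U(P))=U(\gamma\cdot P)$.
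\item We have $U(P)\cap\partial\HH=I(P)$ and $U(P)\cap U(P^*)=\emptyset$.
\item If $Q\subsetneq P$ are compatible, then $\overline{U(Q)}\subset U(P)$. Moreover, $U(P)\cap U(Q^*)$ contains a crosscut joining the two components of $I(P)\cap I(Q^*)$.
\end{enumerate}
\end{proposition}

\p{The groups of the two sides} The following notation accompanies an admissible half-plane $P$ throughout the paper. The geodesic $\ell=\partial P$ covers a curve $\alpha$, and $t$ generates the group of deck transformations preserving $\ell$. The sides of $\alpha$ are $L$ and $R$. They are labeled so that their lifts adjacent to $\ell$ satisfy $\widetilde L\subset P$ and $\widetilde R\subset P^*$.

Let $N_L$ consist of the elements of $N$ supported on $L$. It is a normal subgroup of the mapping class group $\MCG(L)$ of $L$ relative to its boundary. The \textit{preferred lift} of $f\in N_L$ is the lift of $\sigma(f)$ that is the identity on the limit set of $\widetilde R$. Let $H_P\leq\widetilde N$ be generated by $t$ and the preferred lifts of the elements of $N_L$. Exchanging the two sides defines $N_R$ and $H_{P^*}$. Note that $\gamma H_P\gamma^{-1}=H_{\gamma\cdot P}$ for $\gamma\in\widetilde N$.

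\begin{lemma}\label{commute}
The groups $H_P$ and $H_{P^*}$ commute.
\end{lemma}

\begin{proof}
Both groups normalize the deck group and fix the endpoints of $\ell$, so they centralize $t$. Let $f$ and $h$ be preferred lifts of elements of $N_L$ and $N_R$. The two mapping classes commute and $\sigma$ is a homomorphism, so $[f,h]$ is a deck transformation. The limit set of $\widetilde R$ is preserved by $h$ and fixed pointwise by $f$. Hence $[f,h]$ fixes it pointwise and is trivial.
\end{proof}

\begin{lemma}\label{shadow}
There is a constant $C>0$ such that, whenever $\depth_P(z)>C$, there are $f_n\in H_P$ with
\[
\inf_{h\in H_{P^*}}\depth_P(hf_n(z))\longrightarrow\infty .
\]
\end{lemma}

\begin{proof}
Let $f$ be the preferred lift of an element of $N_L$ that is pseudo-Anosov on $L$. Choose one of its two invariant measured geodesic laminations, and let $\nu$ be the resulting measure on the set of leaves in $\widetilde L$. After possibly inverting $f$, we have $\nu(f\cdot A)=\kappa\,\nu(A)$ for some $\kappa>1$ and all Borel sets $A$ of leaves. The group $H_{P^*}$ acts on these leaves by powers of $t$, so it preserves $\nu$.

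For $z\in\HH\cup I(P)$, let $\phi(z)$ be the measure of the set of leaves that separate $z$ from $\ell$. By Fatou's lemma, $\phi$ is lower semicontinuous. The measure of the leaves meeting a ball is bounded in terms of its radius. In particular, $\phi$ is bounded on every set of bounded depth.

An element of $\widetilde N$ respects the side of a geodesic on which $z$ lies, provided that $z$ is far enough from the geodesic. Thus $\phi\circ f-\kappa\phi$ is bounded on $\HH$, and so is $\phi\circ h-\phi$ for each $h\in H_{P^*}$. By the first bound, the limit
\[
u=\lim_{n\to\infty}\kappa^{-n}\,\phi\circ f^n
\]
exists on $\HH$, and it satisfies $u\circ f=\kappa u$ and $|u-\phi|\leq B$ for some $B$. By the second bound and Lemma~\ref{commute}, we have $u\circ h=u$ for all $h\in H_{P^*}$. Therefore
\[
\phi(hf^n(z))\geq\kappa^nu(z)-B ,
\]
and the conclusion of the lemma holds at every point where $u>0$.

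Now let $\xi\in I(P)$, and consider the ray perpendicular to $\ell$ that ends at $\xi$. If it crosses a leaf, then $\phi(\xi)>0$. Otherwise it remains in the lift of the crown around $\alpha$, and so $\xi$ is an endpoint of a leaf. Stable and unstable leaves never share an endpoint. Hence $\phi(\xi)>0$ for one of the two choices of lamination. For this choice, $\phi(f^n(\xi))=\kappa^n\phi(\xi)>B$ for some $n$. By semicontinuity, $u>0$ at all points of $\HH$ near $\xi$.

The set of points where $u>0$ for at least one of the two laminations is $t$-invariant. Since $t$ acts cocompactly on $I(P)$, this set contains all points of sufficiently large depth.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sides}]
Define
\begin{equation}\label{defU}
U(P)=I(P)\cup\Bigl\{z\in\HH:\ \sup_{f\in H_P}\depth_P(f(z))=\infty\Bigr\}.
\end{equation}
By Lemma~\ref{shadow}, this is the union of the $H_P$-translates of $I(P)\cup\{\depth_P>C\}$. It is therefore open and connected. Property (1) holds because $\gamma$ is a quasi-isometry that conjugates $H_P$ to $H_{\gamma\cdot P}$.

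\pit{Property (2)} Suppose that $z\in U(P)\cap U(P^*)$. Lemma~\ref{shadow} gives $f\in H_P$ such that the $H_{P^*}$-orbit of $f(z)$ lies in the interior of $P$. It also gives $h\in H_{P^*}$ such that the $H_P$-orbit of $h(z)$ lies in the interior of $P^*$. This is impossible, as $hf(z)=fh(z)$.

\pit{Property (3)} We claim that $U(P)\cup U(Q^*)=\DD$. Let $\alpha$ and $\beta$ be the curves of $P$ and $Q$. The half-planes bounded by their lifts form finitely many orbits under the deck group, so a single constant $C$ works in Lemma~\ref{shadow} for all of them.

Follow the common perpendicular from $\partial Q$ toward $\partial P$ until it next meets a lift $\ell'$ of $\alpha$ or $\beta$. Either $\ell'=\partial P$, or $\ell'$ separates $\partial Q$ from $\partial P$. The segment we followed projects to an essential arc in a component $Y$ of $S\setminus(\alpha\cup\beta)$. Under iteration of an element of $N$ that is pseudo-Anosov on $Y$, the minimal length of this arc is unbounded. Thus some $\gamma\in\widetilde N$ preserves the classes of $\alpha$ and $\beta$ and satisfies $d(\gamma\cdot\partial Q,\gamma\cdot\partial P)>2C$. Every point of $\HH$ then has depth greater than $C$ in $\gamma\cdot P$ or in $\gamma\cdot Q^*$. The claim follows from (1).

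By the claim and (2), we have $\overline{U(Q)}\subset\DD\setminus U(Q^*)\subset U(P)$. The compact sets $\DD\setminus U(Q^*)$ and $\DD\setminus U(P)$ are disjoint, so some smooth function on $\DD$ equals $0$ on the first and $1$ on the second. A generic intermediate level set is a compact $1$-manifold with an odd number of endpoints in each component of $I(P)\cap I(Q^*)$. One of its components is the required crosscut.
\end{proof}

\section{Tethers}\label{sec:tethers}

In this section, we study one side of a separating curve. Proposition~\ref{chains} will let us compare the open sets of curves that intersect, and Proposition~\ref{moving} will provide substitutes for Dehn twists in $N$.

Fix an admissible half-plane $P$ for which $L$ has genus at least $3k+1$. Choose either orientation of $\alpha$, a short open interval $O\subset\alpha$, and a lift of $O$ to $\ell$. The orientation orders $O$, $I(P)$, and $I(P^*)$, and we use the words \textit{above} and \textit{below} for these orders. We take $t$ to move points upward. Paths starting in $O$ are always lifted to start in the chosen lift of $O$.

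\p{Arcs} By an \textit{arc} we now mean an essential simple arc in $L$ from a point of $O$, called its \textit{foot}, to a point of $\alpha\setminus\overline O$. Its lift ends on a boundary geodesic of $\widetilde L$. This geodesic cuts off an open subinterval of $I(P)$, the \textit{gap} of the arc. We identify isotopic arcs, that is, arcs with the same gap. Distinct gaps are disjoint, so the arcs are linearly ordered. For disjoint arcs, this is the order of their feet.

The group $\MCG(L)$ acts on $I(P)$ through lifts that fix $\ell$ pointwise. This action commutes with $t$ and preserves the order on arcs. On $N_L$, it is the action of the preferred lifts. The map $t$ acts on arcs as a Dehn twist about $\alpha$.

\p{Tethers} A \textit{cap} is a subsurface of genus $k$ with one boundary component. A \textit{tether} is a cap in the interior of $L$ together with a simple path, in the complement of the cap, from a foot in $O$ to the boundary of the cap. Tethers are considered up to isotopy. The frontier of a regular neighborhood of a tether $x$ can be traversed in two directions. After sliding the terminal points out of $O$, we obtain two separating arcs $x^-<x^+$.

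We write $x<x'$ if $x^+<x'^-$. We write $x\to x'$ if $x$ and $x'$ can be drawn disjointly, caps included, with the foot of $x$ below that of $x'$. Since $L$ has genus greater than $2k$, the relation $x\to x'$ implies $x<x'$. It also implies $x'\to tx$, as one sees by dragging the foot of $x$ around $\alpha$. A \textit{chain of length $n$} is a sequence $x_0\to x_1\to\cdots\to x_n$.

\subsection{Chains of tethers}

\begin{proposition}\label{chains}
If $x<x'$, then there are chains from $x$ to $x'$ of every sufficiently large length.
\end{proposition}

The proof rests on two known results.
\begin{enumerate}[label=(\alph*)]
\item (Honda--Kazez--Mati\'c \cite[Lemma 5.2]{HKM}.) If $b<b'$ are arcs, then there are arcs $b=b_0<b_1<\cdots<b_n=b'$ such that consecutive arcs can be drawn disjointly.
\item (Putman \cite{Putman}.) Consider a compact, connected, oriented surface of genus at least $2k+1$ and an open interval in its boundary. The graph whose vertices are the tethers with feet in this interval, and whose edges join disjoint tethers, is connected.
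\end{enumerate}

\begin{lemma}\label{germ}
Let $b$ be a nonseparating arc. Let $w$ and $w'$ be tethers that are disjoint from $b$, with feet below and above the foot of $b$, respectively. Then there are chains from $w$ to $w'$ of every sufficiently large length.
\end{lemma}

\begin{proof}
Cutting $L$ along $b$ gives a connected surface of genus at least $3k$ with two boundary components. The part $O^-$ of $O$ below $b$ lies on one of them, say $\delta$, and the foot of $w'$ lies on the other. In this surface, choose a tether $v$ that has its foot in $O^-$ and is disjoint from $w'$. The graph in (b) for $O^-$ is connected and contains a triangle. Hence it contains a walk $w=v_0,v_1,\ldots,v_n=v$ for every large $n$.

Let $\tau$ be the Dehn twist about $\delta$. Given two disjoint tethers with feet in $O^-$, we can drag the lower foot around $\delta$ until it lies above the other. This keeps the tethers disjoint and changes one of them by $\tau^{\pm1}$. By induction, there are integers $j_i$ with
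\[
w\to\tau^{j_1}v_1\to\cdots\to\tau^{j_n}v_n .
\]
Since $w'$ misses a collar of $\delta$, we also have $\tau^{j_n}v_n\to w'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{chains}]
Take arcs $x^+=b_0<\cdots<b_n=x'^-$ as in (a). Cut $L$ along $b_i\cup b_{i+1}$, and let $M_i$ be the component containing the segment of $O$ between their feet.

The surface $M_i$ is not a disk. Indeed, its boundary contains two, three, or four sides of $b_i\cup b_{i+1}$. If it were a disk, then in the first case the arcs would be isotopic. In the second case, one of them would cut off an annulus, which is impossible because $\partial L$ is connected. In the third case, $L$ would have genus one. We can therefore choose an arc $c_i\subset M_i$ that does not separate $M_i$ and whose foot lies between those of $b_i$ and $b_{i+1}$.

Delete all separating arcs from the list $b_0,c_0,b_1,\ldots,c_{n-1},b_n$. Any two consecutive arcs that remain are disjoint, and their union does not separate $L$. This is clear when one of the two is some $b_i$. If instead $b_i$ was deleted, then $c_{i-1}$ and $c_i$ lie on opposite sides of $b_i$, and neither separates its side.

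The complement of two consecutive arcs is thus connected and has genus at least $3k-1$. It contains a tether whose foot lies between their feet. Also, $x$ is disjoint from $c_0$ and below it, while $x'$ is disjoint from $c_{n-1}$ and above it. We finish by applying Lemma~\ref{germ} to each arc in the list and concatenating the chains.
\end{proof}

\subsection{The action of a normal subgroup}

A \textit{cut} is a nonempty, proper, downward closed set of arcs. It \textit{separates} $b$ from $b'$ if it contains $b$ but not $b'$.

\begin{proposition}\label{moving}
The group $N_L$ has the following properties.
\begin{enumerate}[label=(\arabic*)]
\item Let $\mathcal X$ be a nonempty set of cuts that is invariant under $N_L$ and $\langle t\rangle$. If $w$ is a tether and $b<w^+<b'$, then some cut in $\mathcal X$ separates $b$ from $b'$.
\item There is $T\in N_L$ such that, for any tethers $x$ and $x'$, we have $T^{-n}x<x'<T^nx$ for all large $n$.
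\end{enumerate}
\end{proposition}

\begin{proof}
\pit{Property (1)} A regular neighborhood of $\alpha\cup w$, with the cap of $w$ removed, is a pair of pants bounded by $\alpha$ and two other curves. In a pair of pants, there is just one essential simple arc from $\alpha$ to each boundary component, up to isotopy and reversal. It follows that the arcs strictly between $w^-$ and $w^+$ all cross a single lift of one of the two curves. Likewise, the arcs strictly between $w^+$ and $tw^-$ all cross a single lift of the other. Both sets of arcs are nonempty, so we may assume that $w^-<b$ and $b'<tw^-$.

Let $\varphi\in\MCG(L)$ be a product of one Dehn twist about each of the two curves. On the interval cut off by either lift, every $\varphi$-orbit moves monotonically from one end to the other. Choose the signs of the twists so that $\varphi$ moves both intervals away from $w^+$. Then, in the ordered set of arcs, $b_n=\varphi^nb$ decreases to $w^-$ and $b_n'=\varphi^nb'$ increases to $tw^-$.

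Suppose that no cut in $\mathcal X$ separates $b$ from $b'$. Since $N_L$ is normal in $\MCG(L)$, the set $\varphi^n\mathcal X$ is again invariant under $N_L$ and $\langle t\rangle$. None of its cuts separates $t^jb_n$ from $t^jb_n'$ for any $j$. Hence one of them separates $t^{-1}b_n'$ from $b_n$.

Let $f\in N_L$ be pseudo-Anosov on $L$. Then some cut in $\varphi^n\mathcal X$ separates $ft^{-1}b_n'$ from $fb_n$, and these two arcs converge to $fw^-$. As $f$ preserves no free homotopy class of essential arcs, we have $t^jw^-<fw^-<t^{j+1}w^-$ for some $j$. For large $n$, this gives
\[
t^jb_n<ft^{-1}b_n'<fb_n<t^jb_n' ,
\]
a contradiction.

\pit{Property (2)} Suppose that the $N_L$-orbit of an arc $b$ is bounded above. Its downward closure $X$ is then an $N_L$-invariant cut. Choose tethers $w\to w'$. By (1), one cut of the form $t^jX$ separates $w^-$ from $w'^-$, and another separates $w'^-$ from $tw^-$. But only one cut of this form separates $w^-$ from $tw^-$.

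So the orbit is unbounded above, and $Tb>tb$ for some $T\in N_L$. Then $T^nb>t^nb$ and $T^{-n}b<t^{-n}b$ for $n\geq1$. Every arc lies between two $t$-translates of $b$, and (2) follows.
\end{proof}

\section{First exits}\label{sec:exits}

We now assume that both $L$ and $R$ have genus at least $3k+1$. We use the same interval $O$ for tethers on the two sides. After some definitions, we state the goal of this section as Proposition~\ref{exits}.

\p{Bands, strips, and tracks} Let $x$ be a tether in $L$ and $y$ a tether in $R$. Join their feet in $O$. A regular neighborhood of the result has genus $2k$ and is bounded by an admissible curve. Two lifts of this curve run alongside the lifted tethers and cross $\ell$. The lower one ends in the gaps of $x^-$ and $y^-$, and the upper one ends in the gaps of $x^+$ and $y^+$. The region between these geodesics is the \textit{band} $(x,y)$.

Let $A(x,y)$ and $B(x,y)$ be the half-planes above and below the band, and set
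\[
\strip(x,y)=U(A(x,y)^*)\cap U(B(x,y)^*).
\]
A \textit{track} of $(x,y)$ is a continuous path in $\strip(x,y)$ from $I(P)$ to $I(P^*)$. By Proposition~\ref{sides}(3), each band has a track that is a crosscut. If $x<x'$, then every track of $(x,y)$ starts below every track of $(x',y')$.

The preferred lifts of $f\in N_L$ and $h\in N_R$ take tracks of $(x,y)$ to tracks of $(fx,y)$ and $(x,hy)$, respectively. The map $t$ takes them to tracks of $(tx,ty)$.

\p{Exits} Let $K$ be the component of $\DD\setminus U(P)$ that contains $\overline{I(P^*)}$, and let $V=\DD\setminus K$. In other words, $V$ is $U(P)$ with its holes filled in. It is open, connected, and invariant under $H_P$ and $H_{P^*}$. Since $U(P^*)$ is connected, it lies in $K$.

The domain $V\cap\HH$ is simply connected, and its quotient by $t$ is an essential annulus in $\HH/\langle t\rangle$. Uniformizing this annulus identifies $V$ with $\RR\times(0,1]$. Here $I(P)$ corresponds to $\RR\times\{1\}$, and $t$ acts as a positive translation. The line $E=\RR\times\{0\}$ consists of prime ends. We use two standard consequences of Carath\'eodory's theory \cite[Section 17]{Milnor}. First, the actions of $H_P$ and $H_{P^*}$ extend to $\RR\times[0,1]$. Second, a path in $V$ that converges in $\DD$ to a point of $\HH\setminus V$ converges in $\RR\times[0,1]$ to a point of $E$.

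A track $c$ first leaves $V$ at a point of $\HH$. Its initial segment therefore determines a point $e(c)\in E$, which we call its \textit{exit}. The map $e$ is equivariant for $H_P$ and $H_{P^*}$. The Jordan curve theorem gives the following.
\begin{itemize}
\item[$(*)$] If two disjoint paths in $V$ start at points $\xi<\xi'$ of $I(P)$ and converge to points $p$ and $p'$ of $E$, then $p\leq p'$.
\end{itemize}

\begin{proposition}\label{exits}
Let $c$ be a track of $(x,y)$ and let $c'$ be a track of $(x',y')$. If $x<x'$, then $e(c)<e(c')$, regardless of $y$ and $y'$.
\end{proposition}

We need two lemmas. The first treats bands that are in the same order on both sides. The second will allow us to change the order on the side $R$.

\begin{lemma}\label{order}
If $x<x'$ and $y<y'$, then $\strip(x',y')\subset U(A(x,y))$. In particular, $\strip(x,y)$ and $\strip(x',y')$ are disjoint.
\end{lemma}

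\begin{proof}
Suppose first that $x\to x'$ and $y\to y'$. The curves of the two bands are disjoint and cobound a subsurface of genus $g-4k$, so they are compatible. Proposition~\ref{sides}(3) gives
\[
U(A(x',y'))\subset U(B(x',y')^*)\subset U(A(x,y)).
\]
In general, Proposition~\ref{chains} provides chains of equal length from $x$ to $x'$ and from $y$ to $y'$, and we compose these inclusions. The last assertion follows from Proposition~\ref{sides}(2).
\end{proof}

\begin{lemma}\label{fixedend}
The preferred lift $T$ of any element of $N_R$ has a fixed point in $E$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the family of $T$-invariant compact subsets of $V$. We first show that every point of $V$ has a neighborhood in $\mathcal K$.

\pit{Points of $U(P)$} Choose two curves that fill $L$ and that each bound a subsurface of genus $2k$ in $L$. Each is compatible with $\alpha$. Consider the half-planes $Q\subset P$ bounded by their lifts in $\widetilde L$. Since $T$ fixes the limit set of $\widetilde L$ pointwise, Proposition~\ref{sides} gives $\overline{U(Q)}\in\mathcal K$.

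The curves fill, so the intervals $I(Q)$ cover $I(P)$. The union of the sets $U(Q)$ is therefore a $t$-invariant neighborhood of $I(P)$, and it contains all points of large depth. By \eqref{defU}, its $H_P$-translates cover $U(P)$. Finally, $H_P$ preserves $\mathcal K$ by Lemma~\ref{commute}.

\pit{Points of $V\setminus U(P)$} Such a point lies in a component of the compact set $\DD\setminus U(P)$ other than $K$. It thus has an open neighborhood $W$ that misses $K$ and whose frontier lies in $U(P)$. This frontier is contained in some $F\in\mathcal K$. Add to $F$ all components of $\DD\setminus F$ except the one containing $K$. The result belongs to $\mathcal K$ and contains $W$.

\medskip
Now suppose that $T$ has no fixed point in $E$. Since $T$ commutes with $t$, there is $\epsilon>0$ such that $T$ moves the first coordinate of every point of $\RR\times[0,\epsilon]$ by at least $\epsilon$, always in the same direction. Choose $F\in\mathcal K$ whose $t$-translates cover $\RR\times[\epsilon,1]$. The union of these translates is $T$-invariant and misses some point $z\in V$. The $T$-orbit of $z$ stays in $\RR\times(0,\epsilon)$, so it is unbounded. This is impossible, because $z$ lies in a member of $\mathcal K$.
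\end{proof}

\begin{proof}[Proof of Proposition~\ref{exits}]
Apply Proposition~\ref{moving}(2) to $R$, and let $T$ be the preferred lift of the resulting element of $N_R$. Let $p\in E$ be a fixed point of $T$. Call a tether $w$ in $L$ \textit{$p$-low} if some track of some band $(w,v)$ has exit at most $p$.

We claim that if $w$ is $p$-low and $w_0<w$, then every track $c_0$ of every band $(w_0,v_0)$ has exit at most $p$. Indeed, let $(w,v)$ have a track with exit at most $p$, and choose $n$ with $T^{-n}v_0<v$. The path $T^{-n}c_0$ is a track of $(w_0,T^{-n}v_0)$. By Lemma~\ref{order} and $(*)$, its exit is at most $p$. Since $T$ fixes $p$, the claim follows.

Let $X(p)$ be the set of arcs $b$ such that $b<w^-$ for some $p$-low tether $w$. Translating any track by powers of $t$ gives tracks with exits on either side of $p$. So $X(p)$ is nonempty and, by the claim, proper. It is therefore a cut. By Lemmas~\ref{fixedend} and~\ref{commute}, the cuts $X(p)$ form a nonempty set that is invariant under $N_L$ and $\langle t\rangle$.

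By Proposition~\ref{chains}, there are tethers with $x<w<w'<x'$. By Proposition~\ref{moving}(1), some $X(p)$ separates $x^+$ from $w'^+$. As $x^+\in X(p)$, the claim gives $e(c)\leq p$. As $w'^+\notin X(p)$, the tether $x'$ is not $p$-low, and so $e(c')>p$.
\end{proof}

\section{Crossing bands}\label{sec:crossing}

We keep the setting of Section~\ref{sec:exits}. The next proposition concerns two bands that cross. It says that a path inside $V$ along one of them cannot block the other.

\begin{proposition}\label{noblock}
Let $x_1\to x_3$ be tethers in $L$, and let $y_1\to y_2$ be tethers in $R$. Let $\mu$ be a compact path in $V\cap\strip(x_1,y_2)$ that starts in $I(P)$. Then some track of $(x_3,y_1)$ leaves $V$ without first meeting $\mu$.
\end{proposition}

We introduce a third band $(x_2,y_3)$, as in Figure~\ref{fig:eta}. Let $x_2$ be a tether disjoint from $x_1\cup x_3$ whose foot lies between theirs. Let $y_3$ be the tether that starts just above $y_2$, runs alongside $y_2$ and around its cap, and then follows $y_1$ to the cap of $y_1$. Then $y_2\to y_3$, and $y_3$ lies in a regular neighborhood of $y_1\cup y_2\cup O$.

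\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.9]
\draw[->] (0,0)--(6.5,0) node[right]{$\alpha$};
\node at (-.3,.9){$R$}; \node at (-.3,-.9){$L$};
\draw[dashed,rounded corners] (2.2,-1.6) rectangle (5.7,2.2);
\node at (1.95,1.9){$\eta$}; \node at (5.3,-1.2){$Y$};
\node[hd] (a) at (1.4,-1.1){}; \node[hd] (b) at (3.1,-1.1){};
\node[hd] (c) at (4.2,-1.1){}; \node[hd] (f) at (3.1,1.6){};
\node[hd] (e) at (3.9,.9){};
\draw (1.4,0)--node[left]{$x_1$}(a);
\draw (3.1,0)--node[left]{$x_2$}(b);
\draw (4.2,0)--node[left]{$x_3$}(c);
\draw (3.1,0)--node[left]{$y_1$}(f);
\draw (3.9,0)--node[left]{$y_2$}(e);
\draw[rounded corners=10pt] (4.7,0)--(4.7,1.6)--(f);
\node at (5.05,.7){$y_3$};
\end{tikzpicture}
\caption{The tethers of Section~\ref{sec:crossing}. Shaded disks represent caps.}\label{fig:eta}
\end{figure}

\begin{lemma}\label{push}
There is $h\in\widetilde N$ that permutes the tracks of $(x_2,y_3)$, permutes the tracks of $(x_3,y_1)$, and satisfies $h(\strip(x_1,y_2))\cap V=\emptyset$.
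\end{lemma}

\begin{proof}
Arrange that a segment of $O$ contains the feet of $x_2,x_3,y_1,y_2,y_3$ and lies above the foot of $x_1$. Let $Y$ be a regular neighborhood of the union of this segment with $x_2,x_3,y_1,y_2$, and draw $y_3$ inside $Y$. The subsurface $Y$ has genus $4k$ and a single boundary curve $\eta$. Its complement $Y'$ has genus $g-4k$. Both genera are at least $3k+1$, so Sections~\ref{sec:tethers} and~\ref{sec:exits} apply to $\eta$.

We base tethers for $\eta$ near the point where $\eta$ crosses $O$ just below the segment, and we orient $\eta$ so that it passes from $L$ into $R$ there. We use the lift of $\eta$ that crosses the chosen lift of $O$ at this point.

Extend $x_1$ parallel to $O$ to a tether $\hat x_1$ in $Y'$. Extend $y_2$ and $y_3$ parallel to $O$, within the interior of $R$, to disjoint tethers $\hat y_2$ and $\hat y_3$ in $Y$. The extension of $y_3$ runs between $\alpha$ and the extension of $y_2$, so $\hat y_3\to\hat y_2$. The band $(\hat x_1,\hat y_2)$ across $\eta$ is the same as the band $(x_1,y_2)$ across $\alpha$. Since $R\cap Y'$ has genus at least $k+1$, we may also choose a tether $v$ in $Y'$ that lies in the interior of $R$.

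By Proposition~\ref{moving}(2), some element of $N_{Y'}$ moves $\hat x_1$ above $v$. Let $h$ be its preferred lift, which is the identity on the limit set of the adjacent lift of $Y$. The geodesics bounding $(x_2,y_3)$ and $(x_3,y_1)$ lie in that lift. Thus $h$ fixes their endpoints and permutes the tracks of each band.

We have $v<h\hat x_1$ and $\hat y_3<\hat y_2$. Lemma~\ref{order} gives
\[
h(\strip(x_1,y_2))=\strip(h\hat x_1,\hat y_2)\subset U(A(v,\hat y_3)).
\]
The curve of the band $(v,\hat y_3)$ lies in $R$ and is compatible with $\alpha$. This band crosses the lift of $\eta$ above $\ell$, so $A(v,\hat y_3)\subset P^*$. By Proposition~\ref{sides}(3), the set $U(A(v,\hat y_3))$ lies in $U(P^*)$, which is disjoint from $V$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{noblock}]
Suppose that every track of $(x_3,y_1)$ meets $\mu$ before leaving $V$. Choose crosscuts $r$ and $c$ that are tracks of $(x_3,y_1)$ and $(x_2,y_3)$, respectively. Strips are open, so we may perturb these crosscuts to make $r\cap c$ finite.

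Take $h$ from Lemma~\ref{push}, and set $r_n=h^{-n}r$ and $c_n=h^{-n}c$. These are tracks of the same two bands. Let $s_n$ be the first time that $r_n$ meets $\mu$, and let $s_n'$ be the first time that it leaves $V$. By assumption, $s_n<s_n'$.

\pit{The path $r$ meets $c$ at some time in $[s_n,s_n')$} Follow $\mu$ from its start to $r_n(s_n)$, and then follow $r_n$ on $[s_n,s_n')$. This is a path in $V$ that starts below $c_n$ and converges to $e(r_n)$. By Proposition~\ref{exits}, we have $e(c_n)<e(r_n)$. So the path meets $c_n$, by $(*)$. Lemma~\ref{order} shows that $\mu$ is disjoint from $c_n$. Hence $r_n$ meets $c_n$ during $[s_n,s_n')$, and we apply $h^n$.

\pit{We have $s_n'\leq s_{n+1}$} The point $r_n(s_{n+1})=h(r_{n+1}(s_{n+1}))$ lies in $h(\mu)$. By Lemma~\ref{push}, it is outside $V$.

\medskip
The intervals $[s_n,s_n')$ are therefore pairwise disjoint. Since $r$ is embedded, they give infinitely many points of $r\cap c$, a contradiction.
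\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{maintheorem}]
In case (1), set $k=1$. We check that $N$ is $k$-ample. We then show that a realization would produce a path that contradicts Proposition~\ref{noblock}.

\pit{Step 1: $N$ is $k$-ample} Let $Y$ be a subsurface as in the definition, and let $G$ be the pure mapping class group of its interior. The elements of $N$ supported on $Y$ map onto a normal subgroup of $G$. Every infinite normal subgroup of $G$ contains a pseudo-Anosov element \cite[Corollaries 7.13 and 7.14]{Ivanov}. It thus suffices to show that this subgroup is infinite. Note that $Y$ contains a cap whose boundary is not peripheral in $Y$.

In case (2), normality gives a nontrivial element of $N$ supported on this cap. The mapping class group of the cap is torsion-free and injects into $G$, so we are done.

In case (1), the boundary of the cap and a suitable image of it are intersecting curves in $Y$ that separate $S$. The Dehn twists about them generate a nonabelian free subgroup of $\mathcal I_g$ that injects into $G$ \cite[Chapter 3]{FM}. By hypothesis, $N$ meets this subgroup nontrivially, so we are done again.

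\pit{Step 2: a configuration of curves} Suppose that $N$ has a realization, so that Sections~\ref{sec:sides}--\ref{sec:crossing} apply. Draw a diamond in the sphere $\RR^2\cup\{\infty\}$, as in Figure~\ref{fig:diamond}. We build $S$ by replacing small disks at its corners and at $\infty$ by surfaces with one boundary component. The southern surface $X_s$ has genus $2k$, the northern surface $X_n$ has genus $g-5k$, and the surfaces $X_w$, $X_e$, and $X_\infty$ have genus $k$. What remains of the interior of the diamond is a disk $\Delta$. Fix a lift of $\Delta$ to $\HH$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.85]
\node[hd] (n) at (0,2.4){$X_n$}; \node[hd] (s) at (0,-2.4){$X_s$};
\node[hd] (w) at (-2.4,0){$X_w$}; \node[hd] (e) at (2.4,0){$X_e$};
\node[hd] at (4.3,1.8){$X_\infty$};
\draw (w)--node[above left]{$\partial P$}(n);
\draw (n)--node[above right]{$\partial P'$}(e);
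\draw (e)--node[below right]{$\partial Q$}(s);
\draw (s)--node[below left]{$\partial Q'$}(w);
\draw[dashed] (s)--(n);
\node at (.8,0){$(x_j,y_j)$}; \node at (-.9,0){$\Delta$};
\end{tikzpicture}
\caption{Each edge is labeled by the geodesic that runs along its inner side.}\label{fig:diamond}
\end{figure}

Each edge of the diamond, together with the surfaces at its ends, has a regular neighborhood bounded by an admissible curve. This curve passes through $\Delta$ once, parallel to the edge, and so it has a distinguished lift. Let $P$ and $Q$ be the half-planes on the southeast sides of the lifts for the northwest and southeast edges, respectively. Let $P'$ and $Q'$ be the half-planes on the southwest sides of the lifts for the northeast and southwest edges. Then $Q\subsetneq P$ and $Q'\subsetneq P'$. Both pairs are compatible, since their curves cobound a subsurface containing $X_\infty$. The lift of $\partial X_s$ adjacent to our lift of $\Delta$ cuts off an interval $J\subset I(Q)\cap I(Q')$.

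By Proposition~\ref{sides}(3), there are crosscuts
\[
Z\subset U(P)\cap U(Q^*)\qquad\text{and}\qquad Z'\subset U(P')\cap U(Q'^*)
\]
that separate $J$ from $I(P^*)$ and from $I(P'^*)$, respectively. Perturb them so that $Z\cap Z'$ is finite.

We use the notation $\alpha,L,R,K,V$ of Section~\ref{sec:exits} for $P$, with $\alpha$ oriented eastward in $\Delta$. The genera of $L$ and $R$ are $4k$ and $g-4k$, and both are at least $3k+1$.

In $X_s$, choose two disjoint caps tethered to $\partial\Delta$. Repeatedly dragging the western foot around $\partial X_s$ gives an infinite sequence of tethered caps, each disjoint from the previous one and to the east of it. Do the same in $X_n$, and join corresponding terms by vertical segments in $\Delta$. These segments cross $\alpha$ once. We obtain bands $(x_j,y_j)$ for $j\geq0$, with $x_j\to x_{j+1}$ and $y_j\to y_{j+1}$. The same bands play the same role for $P'$, with east and west exchanged. For each $j$, choose a crosscut $m_j$ that is a track of $(x_j,y_j)$. These crosscuts start in $J$, and they are pairwise disjoint by Lemma~\ref{order}.

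\pit{Step 3: a blocking path} Follow each $m_j$ until it first meets $Z\cup Z'$. Removing the finite set $Z\cap Z'$ from $Z\cup Z'$ leaves finitely many components. Hence there are indices $i$ and $j\geq i+2$ for which $m_i$ and $m_j$ stop on the same component. Proposition~\ref{noblock} holds for either orientation of a curve, so by the symmetry of the diamond we may assume that this component lies in $Z'$.

Let $\mu$ and $\mu'$ be the initial segments of $m_i$ and $m_j$, and let $\omega\subset Z'\setminus Z$ be the subarc joining their endpoints. Together with a subinterval of $J$, the arc $\mu\cup\omega\cup\mu'$ bounds a closed disk $\Omega$. This arc misses $Z$, so $\Omega$ lies on the same side of $Z$ as $J$. The connected set $K$ misses $Z$ and lies on the other side. Thus $\Omega\subset V$.

Let $y$ be the tether in $R$ with cap $X_w$ whose path lies in $\Delta$. Then $y\to y_i$ and $y\to y_j$. Consider any track $r$ of $(x_{i+1},y)$. Since $x_i<x_{i+1}<x_j$, it starts between $\mu$ and $\mu'$. It must therefore meet $\mu\cup\omega\cup\mu'$ before it leaves $V$.

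By Lemma~\ref{order}, the track $r$ misses $\mu'$. To see that it misses $\omega$, slide the path of $x_{i+1}\cup y$ across $\Delta$ onto the southwest edge. This shows that $A(x_{i+1},y)^*\subsetneq Q'$. The two curves cobound a subsurface of genus $k$, so they are compatible. Hence $r$ lies in $U(Q')$, which is disjoint from $Z'$.

Every track of $(x_{i+1},y)$ therefore meets $\mu$ before leaving $V$. But $\mu$ lies in $V\cap\strip(x_i,y_i)$, and we have $x_i\to x_{i+1}$ and $y\to y_i$. This contradicts Proposition~\ref{noblock}, so $N$ has no realization.

\medskip
Finally, the terms of the Johnson filtration and of the derived series of $\mathcal I_g$ are normal in $\MCG(S_g)$, and the quotient of $\mathcal I_g$ by each of them is solvable. They are thus covered by case (1).
\end{proof}

\begin{thebibliography}{HKM07}

\bibitem[BMS23]{BMS}
Katherine Williams Booth, Daniel Minahan, and Roberta Shapiro, \emph{Automorphisms of the fine 1-curve graph}, arXiv:2309.16041.

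\bibitem[BM19]{BM}
Tara E. Brendle and Dan Margalit, \emph{Normal subgroups of mapping class groups and the metaconjecture of Ivanov}, J. Amer. Math. Soc. \textbf{32} (2019), 1009--1070.

\bibitem[CB88]{CB}
Andrew J. Casson and Steven A. Bleiler, \emph{Automorphisms of surfaces after Nielsen and Thurston}, Cambridge University Press, 1988.

\bibitem[Che18]{Chen}
Lei Chen, \emph{On the non-realizability of braid groups by homeomorphisms}, arXiv:1808.08248.

\bibitem[CM19]{CM}
Lei Chen and Vladimir Markovic, \emph{Non-realizability of the Torelli group as area-preserving homeomorphisms}, arXiv:1904.09490.

\bibitem[DGO17]{DGO}
Fran\c{c}ois Dahmani, Vincent Guirardel, and Denis Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017), no.~1156.

\bibitem[Far06]{Farb}
Benson Farb, \emph{Some problems on mapping class groups and moduli space}, Proc. Sympos. Pure Math., vol.~74, Amer. Math. Soc., 2006, pp.~11--55.

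\bibitem[FM12]{FM}
Benson Farb and Dan Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[FH09]{FH}
John Franks and Michael Handel, \emph{Global fixed points for centralizers and Morita's theorem}, Geom. Topol. \textbf{13} (2009), 87--98.

\bibitem[Han85]{Handel}
Michael Handel, \emph{Global shadowing of pseudo-Anosov homeomorphisms}, Ergodic Theory Dynam. Systems \textbf{5} (1985), 373--377.

\bibitem[HKM07]{HKM}
Ko Honda, William H. Kazez, and Gordana Mati\'c, \emph{Right-veering diffeomorphisms of compact surfaces with boundary}, Invent. Math. \textbf{169} (2007), 427--449.

\bibitem[Iva92]{Ivanov}
Nikolai V. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr., vol.~115, Amer. Math. Soc., 1992.

\bibitem[Ker83]{Kerckhoff}
Steven P. Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. (2) \textbf{117} (1983), 235--265.

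\bibitem[LC12]{LeCalvez}
Patrice Le~Calvez, \emph{A periodicity criterion and the section problem on the mapping class group}, arXiv:1202.3106.

\bibitem[MT18]{MT}
Kathryn Mann and Bena Tshishiku, \emph{Realization problems for diffeomorphism groups}, arXiv:1802.00490.

\bibitem[Mar07]{Markovic}
Vladimir Markovic, \emph{Realization of the mapping class group by homeomorphisms}, Invent. Math. \textbf{168} (2007), 523--566.

\bibitem[MS08]{MS}
Vladimir Markovic and Dragomir \v{S}ari\'c, \emph{The mapping class group cannot be realized by homeomorphisms}, arXiv:0807.0182.

\bibitem[Mes92]{Mess}
Geoffrey Mess, \emph{The Torelli groups for genus 2 and 3 surfaces}, Topology \textbf{31} (1992), 775--790.

\bibitem[Mil06]{Milnor}
John Milnor, \emph{Dynamics in one complex variable}, third ed., Princeton University Press, 2006.

\bibitem[Mor87]{Morita}
Shigeyuki Morita, \emph{Characteristic classes of surface bundles}, Invent. Math. \textbf{90} (1987), 551--577.

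\bibitem[Put23]{Putman}
Andrew Putman, \emph{Partial Torelli groups and homological stability}, Algebr. Geom. Topol. \textbf{23} (2023), 3417--3496.

\end{thebibliography}

\end{document}
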